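\documentclass[12pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{named}{\medskipamount}{\medskipamount}{\itshape}{}{\bfseries}{}{.7em}
  {\thmname{#1}\thmnumber{ #2}\thmnote{ (#3)}}
\theoremstyle{named}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\proofname}{\textbf{\textup{Proof}}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\enspace}

\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
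{\Large\bf Mean Convex Ends for Singular Area Minimizers}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\tableofcontents}

\section{Introduction}

This paper gives a short proof of Lohkamp's desingularization theorem
\cite[Theorem~1]{L1}. The theorem concerns a singular area minimizing
hypersurface in a manifold of nonnegative scalar curvature. It says that one
can cut out an arbitrarily small neighborhood of the singular set so that the
rest is conformal to a manifold with positive scalar curvature and smooth mean
convex boundary. Our proof needs no local models of the singularities. The new
boundary is found by minimization.

We first review the background. Then we state the results, explain the plan of
the proof and fix notation.

\subsection{Classical and Recent Techniques}

\head{A. Heredity of Positive Scalar Curvature}
Schoen and Yau \cite{SY} showed that a closed two-sided stable minimal
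hypersurface $H^n$, $n\ge3$, in a manifold of positive scalar curvature is
conformal to a manifold of positive scalar curvature. This permits an induction
over the dimension. For $n\ge7$, however, an area minimizer may have a singular
set $\Sigma$, and the next minimizer may run into it.

\head{B. Surgery along the Singular Set}
Lohkamp's remedy, begun with Christ in \cite{CL}, is to hide $\Sigma$ behind a
mean convex boundary. The construction in \cite{L1} rests on two earlier papers
on skin structures and Martin boundaries. It builds barriers on iterated tangent
cones and transplants them to $H$ along multiscale covers of $\Sigma$. The later
version \cite{L2,L3} develops an isoperimetric theory for a singular conformal
metric on $H$. It again transplants deformations from cones, and it produces a
minimal, possibly singular, boundary.

\head{C. Conformal Blow-Up}
More recent work sends $\Sigma$ to infinity, see He--Shi--Yu \cite{HSY},
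Bi--Hao--He--Shi--Zhu \cite{BHHSZ}, Brendle--Wang \cite{BW} and Bi--Zhu
\cite{BZ}. The outcome is a complete manifold, in general with a weight, rather
than a compact one with boundary. Our Ch.\,\ref{ch:shield} belongs to this line.
From \cite{BW} we take the idea of blowing up with a function defined on the
ambient space, at the expense of the slack in the stability inequality. The
passage from a weight to a conformal factor is recorded in \cite{BZ}. The papers
\cite{BW,BZ} use the quantitative estimates of Cheeger--Naber and
Naber--Valtorta. For us the Hausdorff dimension of $\Sigma$ suffices, as it does
for Wang--Wang--Xie \cite{WWX} in their study of $L^\infty$-metrics.

\head{D. Bubbles as Boundaries}
We locate the boundary with Gromov's $\mu$-bubbles \cite{G1} and the shielding
functions of Lesourd--Unger--Yau \cite{LUY}. The closest work here is that of
Wang--Zhu \cite{WZ1,WZ2} and Chen \cite{C} on open manifolds. In particular,
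\cite[Prop.~1.11]{C}, applied there in low dimensions, exhausts a complete
manifold of positive scalar curvature by compact domains that carry positive
scalar curvature metrics with minimal boundary. Theorem~\ref{thm2} below is a
statement of this kind, and we claim no priority for the principle behind it.
Our contribution is the treatment of singular bubbles in Ch.\,\ref{sec:second}
and the resulting proof of Lohkamp's theorem. No result of the papers mentioned
in B, C and D is used.

\subsection{Statement of Results}

Let $H^n\subset M^{n+1}$ be a compact connected area minimizing hypersurface in
a smooth manifold of nonnegative scalar curvature. Let $g_H$ be its induced
metric, and assume that its singular set $\Sigma$ is nonempty. As in \cite{L1},
the regular part carries a unit normal field. Mean curvatures are normalized so
that the boundary of a Euclidean ball has positive mean curvature.

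\begin{theorem}[Mean Convex Ends]\label{thm1}
Every neighborhood $U\subset H$ of $\Sigma$ contains a smoothly bounded open
neighborhood $W$ of $\Sigma$ such that $H\setminus W$ carries a smooth metric
$g^+$ with the following properties:
\begin{enumerate}
\item[(i)] $g^+$ is conformal to $g_H$,
\item[(ii)] $g^+$ has positive scalar curvature,
\item[(iii)] the boundary of $(H\setminus W,g^+)$ has positive mean curvature.
\end{enumerate}
\end{theorem}

When $U$ is the $\ve$-neighborhood of $\Sigma$, this is \cite[Theorem~1]{L1}. We
reduce it to a statement about smooth manifolds. Here and below, $R$ denotes
scalar curvature and $h$ denotes mean curvature.

\begin{theorem}[Truncation of Shielded Domains]\label{thm2}
Let $(D^n,g)$, $n\ge3$, be a compact manifold with smooth boundary and $R>0$,
and let $K\subset\inte D$ be compact. Assume that there is a smooth function
$\mu\ge0$, vanishing near $K$, such that
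\begin{equation}\label{shield}
R+\frac{n}{n-1}\,\mu^2-2|\nabla\mu|>0\ \text{ on } D,
\qquad h+\mu>0\ \text{ on }\p D .
\end{equation}
Then there is a smooth compact domain $\Omega$ with
$K\subset\Omega\subset\inte D$ on which $g$ is conformal to a metric with $R>0$
and $h>0$.
\end{theorem}

The two standard consequences of Theorem~\ref{thm1} are the following, compare
\cite[Theorems~2 and~3]{L1}.

\begin{corollary}[Barriers and Doubles]\label{cor3}
Every integral $(n-1)$-cycle in $(H\setminus W,g^+)$ is homologous there to a
mass minimizer disjoint from $\p W$. After a change in an arbitrarily thin
collar of $\p W$, the metric $g^+$ extends by reflection to a smooth metric of
positive scalar curvature on the double of $H\setminus W$.
\end{corollary}

\subsection{Outline of the Argument}

\head{A. From Stability to Shielding}
A sum of poles placed along $\Sigma$ makes $H\setminus\Sigma$ conformally
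complete. Completeness leaves enough room to construct a function $\mu$ with
\eqref{shield}, for a suitable conformal metric on a large compact domain. This
is the only step that involves $H$.

\head{B. Minimality and Traces}
Put $\gamma=2(n-1)/(n-2)$. A smooth domain $\Omega$ has the conformal metric we
want as soon as the form
\begin{equation}\label{Q}
Q_\Omega(f)=\int_\Omega\Big(\gamma|\nabla f|^2+\tfrac12Rf^2\Big)+\int_{\p\Omega}hf^2
\end{equation}
is positive definite. Suppose for a moment that a smooth $\Omega\supset K$
minimizes perimeter plus $\int_\Omega\mu$, so that $h\ge-\mu$. Removing the
superlevel sets of $F=\mu f^2$ from $\Omega$ cannot lower this energy. Hence
$\int_{\p\Omega}F+\int_\Omega\mu F\le\int_\Omega|\nabla F|$, and so
\[
\int_{\p\Omega}\mu f^2\le\int_\Omega\gamma|\nabla f|^2
+\Big(|\nabla\mu|-\frac{n}{2(n-1)}\mu^2\Big)f^2 .
\]
By \eqref{shield}, $Q_\Omega$ is positive definite.

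\head{C. Singular Bubbles}
For $n\ge8$ the minimizer may be singular, and smoothing its boundary gives no
control of the trace inequality. But this inequality is needed only where $h<0$.
We therefore minimize a second time, inside an inner parallel set of the first
minimizer. The new prescribed mean curvature is positive, except in a very thin
layer along the boundary of the parallel set. Every boundary point in this layer
is almost touched by an exterior ball of fixed size, and so it is regular. Thus
all singular points lie in the mean convex part, where smoothing does no harm.

\head{D. Organization of the Paper}
Ch.\,\ref{ch:shield} constructs $\mu$, and Ch.\,\ref{ch:bubbles} treats the two
minimization problems. The theorems are derived in Ch.\,\ref{ch:ends}. The
smoothing result used there is proved in Ch.\,\ref{ch:smooth}.

\subsection{Setup and Notation}

We write $N=H\setminus\Sigma$, and $A$ denotes the second fundamental form of
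$N$. We use only these classical facts about $H$.
\begin{description}
\item[(H1)] $\Sigma$ is compact and has Hausdorff dimension at most $n-7$
\cite{F}. In particular $n\ge7$ and $\HH^{n-6}(\Sigma)=0$.
\item[(H2)] $N$ is a smooth minimal hypersurface of finite volume, and it is
connected \cite[Theorem~A]{I}. Moreover $A\not\equiv0$. Otherwise all tangent
cones would be hyperplanes, and $\Sigma$ would be empty.
\item[(H3)] Stability, the Gauss equation and $R_M\ge0$ give
\[
\int_N|\nabla f|^2+\tfrac12Rf^2\ \ge\ \tfrac12\int_N|A|^2f^2
\qquad\text{for } f\in C_c^\infty(N).
\]
\end{description}
On the boundary of a domain, $\nu$ is the outer unit normal and $h=\dv\nu$. The
volume and the perimeter of a set $E$ are $|E|$ and $P(E)$. The letter $C$
denotes constants that may change from line to line.

\section{Shielding the Singular Set}\label{ch:shield}

In this chapter we reduce Theorem~\ref{thm1} to Theorem~\ref{thm2}. We work on
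$N$ with the metric $g=g_H$.

\subsection{Poles along \texorpdfstring{$\Sigma$}{Sigma}}

\begin{lemma}[Spectral Gap]\label{gap}
There is a $\delta>0$ such that
$\int_N|\nabla f|^2+|A|^2f^2\ge6\delta\int_Nf^2$ for all $f\in C_c^\infty(N)$.
\end{lemma}

\begin{proof}
Otherwise there are $f_j$ with $\int f_j^2=1$ and
$\int|\nabla f_j|^2+|A|^2f_j^2\to0$. By (H2), a subsequence converges in
$L^2_{loc}(N)$ to a constant, and this constant is zero. Embed a compact
neighborhood of $H$ in $M$ isometrically into a Euclidean space. There $N$ has
bounded mean curvature, so the Michael--Simon inequality \cite{MS} gives
$\|f_j\|_{L^{2n/(n-2)}}\le C\|f_j\|_{H^1}\le C$. Since $N$ has finite volume,
H\"older's inequality shows that the integrals of $f_j^2$ outside a large
compact set are uniformly small. Hence $\int f_j^2\to0$, a contradiction.
\end{proof}

We keep this $\delta$ for the rest of the chapter.

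\begin{lemma}[Complete Blow-Up]\label{blow}
There is a smooth function $w\ge1$ on $N$ such that $\Delta w\le4\delta$ and
$w^{2/3}g$ is complete.
\end{lemma}

\begin{proof}
For $p\in\Sigma$ let $r=\dist_M(p,\cdot)$. As $N$ is minimal, the Laplacian on
$N$ of an ambient function is the trace of its Hessian over $TN$. Thus
$\Delta(r^2/2)=n+O(r^2)$, and
\[
\Delta r^{3-n}=(n-3)\,r^{1-n}\big((n-1)|\nabla r|^2-n+O(r^2)\big)\le0
\qquad\text{for } r\le r_0,
\]
where $r_0>0$ is independent of $p$. Multiply $r^{3-n}$ by a fixed cutoff
function of $r$, equal to $1$ for $r\le r_0/2$ and to $0$ for $r\ge r_0$. We get
functions $\Gamma_p\ge0$ with $\Delta\Gamma_p\le C$ on $N$, uniformly in $p$.

Let $\ve>0$. By (H1), for each $k\ge1$ there is a finite cover of $\Sigma$ by
balls of $M$, centered on $\Sigma$, whose radii satisfy
$\sum r_i^{n-6}\le2^{-k}\ve$. List all these balls, for all $k$, as
$B_{r_i}(p_i)$, and put
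\[
w=1+\sum_i r_i^{\,n-6}\,\Gamma_{p_i}.
\]
The series converges smoothly on compact subsets of $N$. For small $\ve$ we have
$\Delta w\le C\ve\le4\delta$ and $r_i\le r_0/4$ for all $i$. In particular,
$w^{1/3}\ge c/r_i$ on $N\cap B_{2r_i}(p_i)$, with $c=c(n)>0$.

Suppose that a divergent path in $N$ has finite length for $w^{2/3}g$. Then it
has finite $g$-length and converges to some $p\in\Sigma$. The point $p$ lies in
balls $B_{r_i}(p_i)$ of arbitrarily small radius. For each of them, the final
piece of the path of $g$-length $r_i$ stays in $B_{2r_i}(p_i)$, so it has length
at least $c$ for $w^{2/3}g$. This is impossible for a path of finite length.
\end{proof}

Put $\ell=w^{1/3}$. For $f\in C_c^\infty(N)$, expanding
$0\le\int|\nabla f-\frac12f\nabla\log w|^2$ and integrating by parts gives
\[
\frac12\int_N|\nabla f|^2
\ge\int_N\Big(\frac18|\nabla\log w|^2-\frac{\Delta w}{4w}\Big)f^2
\ge\int_N\big(|\nabla\log\ell|^2-\delta\big)f^2 .
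\]
Add (H3) and one half of the inequality in Lemma~\ref{gap}. The terms with
$|A|^2$ cancel, and we obtain
\begin{equation}\label{hardy}
\int_N2|\nabla f|^2+\tfrac12Rf^2\ \ge\ \int_N\big(2\delta+|\nabla\log\ell|^2\big)f^2 .
\end{equation}

\subsection{Shielding Functions}

\begin{proposition}[Shielded Domains]\label{domains}
For every compact $K\subset N$ there are a smooth compact domain $D\subset N$, a
metric $\hat g$ on $D$ conformal to $g$, and a function $\hat\mu$, such that
$(D,\hat g,K,\hat\mu)$ satisfies the hypotheses of Theorem~\ref{thm2}.
\end{proposition}

\begin{proof}
Since $\ell^2g$ is complete, smoothing half of its distance function from a
point \cite{GW} gives a smooth proper function $\rho$, bounded below, with
$|\nabla\rho|\le\ell$. Subtract a constant so that $\rho<0$ on $K$. Let $\chi$
be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on
$[1,\infty)$. For a regular value $T>2$ of $\rho$ put
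\[
\theta(x)=\frac{4\chi(x)}{T-x},\qquad
\mu=\ell\cdot\theta(\rho)\quad\text{on }\{\rho<T\}.
\]
We have $\theta'=\theta^2/4$ on $[1,T)$ and $0\le\theta'\le C/T$ on
$(-\infty,1]$. Take $T$ so large that $\ell^2\theta'(\rho)\le\delta$ on the
compact set $\{\rho\le1\}$. Then
\begin{equation}\label{gradmu}
|\nabla\mu|\le\mu|\nabla\log\ell|+\ell^2\theta'(\rho)
\le\tfrac12\mu^2+|\nabla\log\ell|^2+\delta .
\end{equation}

Choose a connected smooth compact domain in $N$ that contains $\{\rho\le T\}$ in
its interior. Let $u>0$ be its first Dirichlet eigenfunction for the operator
$-2\Delta+\frac12R-2\delta-|\nabla\log\ell|^2$. The eigenvalue is nonnegative by
\eqref{hardy}, so
\begin{equation}\label{V}
V:=\tfrac12R-2\,\frac{\Delta u}{u}\ \ge\ 2\delta+|\nabla\log\ell|^2 .
\end{equation}
Write $u^2=e^{(n-1)\omega}$, and put $\hat g=e^{2\omega}g$ and
$\hat\mu=e^{-\omega}\mu$. The transformation law for scalar curvature gives
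\[
\tfrac12e^{2\omega}\hat R
=\tfrac12R-(n-1)\Delta\omega-\tfrac{(n-1)(n-2)}2|\nabla\omega|^2
=V+\tfrac{n-1}2|\nabla\omega|^2>0 .
\]
By \eqref{gradmu} and \eqref{V}, we have $|\nabla\mu|<V+\frac12\mu^2$. Therefore
\begin{align*}
e^{2\omega}|d\hat\mu|_{\hat g}\le|\nabla\mu|+\mu|\nabla\omega|
&<V+\tfrac12\mu^2+\tfrac1{2(n-1)}\mu^2+\tfrac{n-1}2|\nabla\omega|^2\\
&=e^{2\omega}\Big(\tfrac12\hat R+\tfrac n{2(n-1)}\hat\mu^2\Big).
\end{align*}
This is the first condition in \eqref{shield}. As $T'\nearrow T$, the level sets
$\{\rho=T'\}$ have bounded mean curvature for $\hat g$, while $\hat\mu\to\infty$
uniformly on them. So $D=\{\rho\le T'\}$ satisfies the second condition for $T'$
close to $T$. Finally, $\hat\mu=0$ on the neighborhood $\{\rho<0\}$ of $K$.
\end{proof}

\section{Bubbles and Trace Inequalities}\label{ch:bubbles}

We now consider data $(D,g,K,\mu)$ as in Theorem~\ref{thm2}. After enlarging
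$K$, we may assume that it is a smooth compact domain. We extend $g$ slightly
beyond $\p D$, so that perimeters include the part on $\p D$.

\subsection{Barriers and Distance Functions}

For a smooth function $\psi$ put
\[
\cA_\psi(E)=P(E)+\int_E\psi .
\]
Sets of finite perimeter are normalized so that $\p E$ is the support of the
perimeter measure. A set $E\Subset\inte D$ is a \emph{$\psi$-bubble} if it
minimizes $\cA_\psi$ under all changes supported in some neighborhood of $\p E$.
A set $E$ is \emph{$\Lambda$-minimizing} in an open set $O$ if
$P(E)\le P(E')+\Lambda|E\triangle E'|$ whenever $E\triangle E'\Subset O$.

We recall the standard regularity theory, see \cite[Ch.\,21, 26, 28]{Ma} and,
for Riemannian manifolds, \cite{Mo}.
\begin{description}
\item[(B1)] A $\psi$-bubble $E$ can be taken open. Its boundary is the disjoint
union of a smooth hypersurface $\reg\p E$, on which $h=-\psi$, and a compact
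singular set $S$ with $\HH^{n-1}(S)=0$. Moreover $P(E)=\HH^{n-1}(\p E)$.
\item[(B2)] A boundary point of a $\Lambda$-minimizing set is regular if it lies
on the boundary of a smooth ball contained in the set or in its complement.
Indeed, a minimizing cone contained in a half-space is that half-space
\cite[Theorem~15.5]{Gi}.
\item[(B3)] A sequence of $\Lambda$-minimizing sets in $O$ subconverges in
$L^1_{loc}$ to a $\Lambda$-minimizing set. Every limit in $O$ of singular
boundary points is a singular boundary point of the limit set.
\end{description}
We also use that the perimeter of a set is at most the $\HH^{n-1}$-measure of
its topological boundary \cite[Prop.~3.62]{AFP}.

The next two lemmas are familiar, and we include their proofs. The second one
combines Calabi's support functions \cite{Ca} with the Heintze--Karcher estimate
\cite{HK}.

\begin{lemma}[Maximum Principle]\label{max}
Let $x\in\p E$, and suppose that removing from $E$ a subset of a small
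neighborhood of $x$ never decreases $\cA_\psi$. Let $b$ be smooth near $x$, with
$|\nabla b|=1$ and $b\ge b(x)$ on $E$. Then $\Delta b(x)\ge\psi(x)$.
\end{lemma}

\begin{proof}
Suppose that $\Delta b(x)<\psi(x)$. Put $b'=b+\dist(x,\cdot)^4$ and
$X=\nabla b'/|\nabla b'|$. Then $\dv X(x)=\Delta b(x)$, so $\dv X<\psi$ on a
small ball $B$ around $x$. For small $\ve>0$, the set
$G=E\cap B\cap\{b'<b(x)+\ve\}$ has positive volume and compact closure in $B$.
For almost every such $\ve$, the divergence theorem gives
\[
P(E\setminus G)-P(E)\le\int_G\dv X<\int_G\psi ,
\]
because $|X|=1$ and $X$ is the outer normal of $G$ along the new boundary. Thus
$\cA_\psi(E\setminus G)<\cA_\psi(E)$, a contradiction.
\end{proof}

\begin{lemma}[Inner Parallel Sets]\label{parallel}
Let $E$ be a $\psi$-bubble and $d=\dist(\cdot,D\setminus E)$. There are
$C,t_0>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $0<d(x)\le t_0$, there is a smooth function $b\ge d$ near $x$,
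with $b(x)=d(x)$ and $|\nabla b|=1$, such that
\[
\Delta b(x)\le\psi(x)+C\,d(x),\qquad\nabla^2b(x)\le\frac2{d(x)}\,g .
\]
\item[(ii)] $P(\{d>t\})\le(1+Ct)\,P(E)$ for $0<t\le t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_0$ small compared with $\dist(\p E,\p D)$, the injectivity radius and
the curvature scale. Let $r=d(x)$, and let $y\in\p E$ be a nearest point to $x$.
By (B2), $y$ is regular, and the segment from $y$ to $x$ is normal to $\p E$.

Near $y$, push $\p E$ outwards by the normal height
$\frac r{2(n-1)}\dist(y,\cdot)^2$. The new hypersurface $\Pi$ avoids $E$, is
tangent to $\p E$ at $y$, and has mean curvature $-\psi(y)-r$ there. The segment
minimizes the distance from $x$ to $\p E$, so its index form is nonnegative. The
bending makes this form positive definite. Hence the closed segment contains no
focal point of $\Pi$, and the normal distance $b$ from $\Pi$ is smooth on a
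neighborhood of the segment.

Near $x$ we have $d\le b\le\dist(y,\cdot)$, with equality at $x$. This gives the
Hessian bound. Along the segment, $\Delta b$ starts at $\psi(y)+r$ and satisfies
\[
(\Delta b)'=-|\nabla^2b|^2-\Ric(\nabla b,\nabla b)\le C .
\]
Since $|\psi(x)-\psi(y)|\le Cr$, this proves (i).

As we have seen, every point of $\{d=t\}$ has the form $\exp_y(-t\nu)$, where
$y$ is regular and the segment has no focal point of $\p E$ before its end. The
same differential inequality, for the distance from $\p E$, bounds the
logarithmic derivative of the Jacobian of the normal exponential map from above.
So this Jacobian is at most $1+Ct$, and the area formula gives
$\HH^{n-1}(\{d=t\})\le(1+Ct)P(E)$. This proves (ii).
\end{proof}

\subsection{Bubbles with Mean Convex Singularities}\label{sec:second}

Here is the main step. Let $C^\infty_*(E)$ denote the set of functions in
$H^1(E)$ that are smooth on the manifold with boundary $E\cup\reg\p E$. By a
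partition of unity and mollification, it is dense in $H^1(E)$.

\begin{proposition}[Second Bubble]\label{second}
For every sufficiently small $\eta>0$ there are a smooth function $\psi\le\mu$
and a $\psi$-bubble $E\supset K$ such that
\begin{enumerate}
\item[(i)] $\psi<0$ on the singular set of $\p E$,
\item[(ii)] for all $f\in C^\infty_*(E)$, the function $F=\mu f^2$ satisfies
\[
(1-\eta)\int_{\p E}F+\int_E(\mu-3\eta)F\ \le\ (1+\eta)\int_E|\nabla F| .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: The first bubble.}
Let $\eta<1$ be so small that $h+\mu-2\eta>0$ on $\p D$. Choose a smooth
$\psi_0\le\mu-2\eta$, with equality on $\supp\mu\cup\p D$, such that
$h_{\p K}+\psi_0<0$ on $\p K$. By compactness in $BV$, there is a minimizer
$E_0$ of $\cA_{\psi_0}$ among all sets between $K$ and $D$. Let $m$ be the
minimum.

Lemma~\ref{max}, applied to the signed distance from $\p D$, shows that $\p E_0$
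avoids $\p D$. Applied to the complement of $E_0$, to $-\psi_0$ and to the
signed distance from $\p K$, it shows that $\p E_0$ avoids $K$. Thus $E_0$ is a
$\psi_0$-bubble. Put
\[
d=\dist(\cdot,D\setminus E_0),\qquad\Lambda=1+\max|\psi_0| .
\]
The isoperimetric inequality for small volumes gives a $v>0$ such that
\begin{equation}\label{iso}
2\Lambda|G|\le\eta\,P(G)\qquad\text{whenever } G\subset D,\ |G|\le v .
\end{equation}
Let $E_t=\{d>t\}$, and let $C,t_0$ be the constants of Lemma~\ref{parallel} for
$E_0$. By part (ii) of that lemma, we can fix $t\in(0,t_0)$ so small that
$K\subset\{d>2t\}$, $Ct<\eta$ and
\begin{equation}\label{choice}
\cA_{\psi_0}(E_t)+|\{t<d<2t\}|\ \le\ m+\eta v .
\end{equation}

\textbf{Step 2: The second bubble.}
For $0<s<t$ choose a smooth function $\psi$ with
$-\Lambda\le\psi\le\psi_0+\eta$ and
\[
\psi=\psi_0+\eta\ \text{ on }\{d\le t\},\qquad
\psi=-\Lambda\ \text{ on }\{d\ge t+s\}.
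\]
Note that $\psi\le\mu$ and $|\psi|\le\Lambda$. Let $E$ minimize $\cA_\psi$ among
all sets between $K$ and $\{d\ge t/2\}$. Since $\psi\le\psi_0$ on $K$, the
boundary of $E$ avoids $K$, as in Step~1.

We claim that $\overline E\subset E_t$. Let $x$ minimize $d$ on $\overline E$,
and suppose that $d(x)\le t$. The function $d$ has no positive local minimum, so
$x\in\p E$. The function $b$ of Lemma~\ref{parallel}(i) satisfies
$b\ge d\ge b(x)$ on $E$ near $x$. Now Lemma~\ref{max} gives
\[
\psi_0(x)+\eta=\psi(x)\le\Delta b(x)\le\psi_0(x)+Ct,
\]
contrary to the choice of $t$. This proves the claim. So $E$ touches neither
obstacle, and it is a $\psi$-bubble.

Compare $E$ with $E_t$. We have $\cA_\psi(E)\le\cA_\psi(E_t)$, and
$\psi\le\psi_0$ on $\{d\ge2t\}$. With \eqref{choice}, it follows that
\begin{equation}\label{almost}
\cA_{\psi_0}(E)\le\cA_{\psi_0}(E_t)+\int_{E_t\setminus E}(\psi-\psi_0)\le m+\eta v .
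\end{equation}

\textbf{Step 3: Regularity in the layer.}
We show that, for small $s$, the set $\{d\le t+s\}$ contains no singular point
of $\p E$. This implies (i), since $\psi=-\Lambda$ elsewhere.

Otherwise there are $s_j\to0$ and corresponding minimizers with singular points
$x_j\to x$, where $d(x)=t$. All these minimizers are $\Lambda$-minimizing in the
fixed open set $\{d>t/2\}\setminus K$. By (B3), they subconverge to a
$\Lambda$-minimizing set $E_\infty\subset\{d\ge t\}$ with a singular point at
$x$. Let $y\in\p E_0$ be a nearest point to $x$. The open ball $B_t(y)$ lies in
$\{d<t\}$, so it is disjoint from $E_\infty$, and $x$ lies on its boundary. This
contradicts (B2). We now fix $s$.

\textbf{Step 4: The trace inequality.}
For $r>0$ let $G=E\cap\{F>r\}$, and put
\[
\alpha=\HH^{n-1}(E\cap\{F=r\}),\qquad\beta=\HH^{n-1}(\reg\p E\cap\{F>r\}).
\]
For almost every $r$, we have $\alpha<\infty$ and
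$\HH^{n-1}(\reg\p E\cap\{F=r\})=0$. Looking at the topological boundaries and
using (B1), we then get
\[
P(G)\le\alpha+\beta,\qquad P(E\setminus G)\le P(E)+\alpha-\beta .
\]
Since $G\subset\supp\mu$, the set $E\setminus G$ contains $K$. So it competes in
both minimization problems.

If $|G|\ge v$, we use the first problem. From
$m\le\cA_{\psi_0}(E\setminus G)$ and \eqref{almost} we get
\[
\beta+\int_G\psi_0\le\alpha+\eta v\le\alpha+\eta|G| .
\]
If $|G|<v$, we use the second problem. From
$\cA_\psi(E)\le\cA_\psi(E\setminus G)$ and \eqref{iso} we get
\[
\beta+\int_G\psi_0\le\alpha+\int_G(\psi_0-\psi)\le\alpha+2\Lambda|G|
\le\alpha+\eta(\alpha+\beta).
\]
On $G$ we have $\psi_0=\mu-2\eta$. So in both cases
\[
(1-\eta)\beta+\int_G(\mu-3\eta)\le(1+\eta)\alpha .
\]
Integration over $r$ and the coarea formula give (ii).
\end{proof}

\section{Mean Convex Boundaries}\label{ch:ends}

We now smooth the second bubble and choose the conformal factor. The smoothing
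is supplied by the following result, proved in Ch.\,\ref{ch:smooth}.

\begin{proposition}[Relative Smoothing]\label{smoothing}
Let $E$ be a $\psi$-bubble with $\psi<0$ on its singular set, and put
$Z=\p E\cap\{\psi\ge0\}$. There are smooth compact domains
$\Omega_j\subset\overline E$ such that
\begin{enumerate}
\item[(i)] each compact subset of $E$ lies in $\Omega_j$ for all large $j$,
\item[(ii)] all $\Omega_j$ agree with $\overline E$ in one fixed neighborhood of $Z$,
\item[(iii)] $h>0$ on $\p\Omega_j\setminus Z$.
\end{enumerate}
\end{proposition}

\subsection{The Robin Problem}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm2}}}]
Let $\psi$ and $E$ be as in Proposition~\ref{second}. In part (ii) of that
proposition, insert $|\nabla F|\le|\nabla\mu|f^2+2\mu|f||\nabla f|$ and
\[
2(1+\eta)\mu|f||\nabla f|\le(1-\eta)\gamma|\nabla f|^2
+\frac{(1+\eta)^2}{(1-\eta)\gamma}\,\mu^2f^2 .
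\]
Divide by $1-\eta$, and note that $1-1/\gamma=\frac n{2(n-1)}$. For
$\eta\le1/2$ we obtain
\[
\int_{\p E}\mu f^2\le\int_E\gamma|\nabla f|^2
+\Big(|\nabla\mu|-\frac n{2(n-1)}\mu^2+C\eta\Big)f^2,
\]
where $C$ depends only on $\max\mu$ and $\max|\nabla\mu|$. By \eqref{shield} and
the compactness of $D$, we can fix $\eta$ so small that the bracket is at most
$\frac12R-\eta$.

The set $Z=\p E\cap\{\psi\ge0\}$ is a compact subset of $\reg\p E$, so the trace
on $Z$ is continuous on $H^1(E)$. By density,
\begin{equation}\label{trace}
\int_Z\mu f^2+\eta\int_Ef^2\ \le\ \int_E\gamma|\nabla f|^2+\tfrac12Rf^2
\qquad\text{for all } f\in H^1(E).
\end{equation}

Let $\Omega_j$ be given by Proposition~\ref{smoothing}. We claim that the form
$Q_{\Omega_j}$ of \eqref{Q} is positive definite on $H^1(\Omega_j)$ for large
$j$. On $\p\Omega_j$ we have $h=-\psi\ge-\mu$ along $Z$, and $h>0$ elsewhere. If
the claim fails, then, since $R>0$, along a subsequence there are $f_j$ with
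\[
\int_{\Omega_j}\gamma|\nabla f_j|^2+\tfrac12Rf_j^2\ \le\ \int_Z\mu f_j^2=1 .
\]
The $H^1$-norms of the $f_j$ are bounded. A subsequence converges weakly in
$H^1$ to a function $f$, both on relatively compact open subsets of $E$ and on a
fixed collar of $Z$ in $E$. By lower semicontinuity, $f\in H^1(E)$ and the right
side of \eqref{trace} is at most $1$. By compactness of the trace,
$\int_Z\mu f^2=1$. Now \eqref{trace} forces $f=0$, a contradiction.

Fix $\Omega=\Omega_j\supset K$ with $Q_\Omega$ positive definite. The last step
is the usual one, compare \cite{E}. The form $Q_\Omega$ is coercive on
$H^1(\Omega)$, so it remains positive definite after subtracting
$\ve\int_{\p\Omega}f^2$ for a small $\ve>0$. On each component of $\Omega$, the
first eigenfunction $\varphi$ of this new form is smooth and positive up to the
boundary. It satisfies
\[
-\gamma\Delta\varphi+\tfrac12R\varphi=\lambda\varphi\ \text{ with }\lambda>0,
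\qquad\gamma\,\p_\nu\varphi+h\varphi=\ve\varphi .
\]
Therefore the metric $\varphi^{4/(n-2)}g$ has scalar curvature
$2\lambda\varphi^{-4/(n-2)}>0$ and boundary mean curvature
$\ve\varphi^{-2/(n-2)}>0$.
\end{proof}

\subsection{Removal of the Singular Set}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{thm1}}}]
We may assume that $U$ is open. Then $K=H\setminus U$ is a compact subset of
$N$. Proposition~\ref{domains} and Theorem~\ref{thm2} give a smooth compact
domain $\Omega$ with $K\subset\Omega\subset N$. They also give a metric $g^+$ on
$\Omega$ with $R>0$ and $h>0$ that is conformal to $\hat g$, and hence to $g_H$.
Put $W=H\setminus\Omega$.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Corollary~\ref{cor3}}}]
A mass minimizer in the given homology class exists by the compactness theorem
for integral currents. It avoids the strictly mean convex boundary by the
maximum principle \cite{W}. The second assertion is the doubling theorem for
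metrics with $R>0$ and $h>0$, see \cite{A,BH}.
\end{proof}

\section{Smoothing near Mean Convex Singularities}\label{ch:smooth}

It remains to prove Proposition~\ref{smoothing}. This is a relative version of
Gromov's smoothing of mean convex bubbles \cite{G2}. We give a full proof by
Richberg's method of local maxima \cite{R}.

Call a smooth function \emph{mean convex} at a point if its Hessian has positive
trace on every hyperplane. This condition is open, and it is preserved by convex
combinations. If $\phi$ is mean convex along a regular level set $\{\phi=a\}$,
then $\{\phi\le a\}$ has $h>0$ there.

We use the regularized maximum \cite[Lemma~I.5.18]{D}. For an even smooth
probability density $\vartheta$ supported in $[-1,1]$, it is defined by
\[
{\max}_\delta(a_0,\dots,a_k)=\int\max_i\,(a_i+\delta\xi_i)\,\prod_i\vartheta(\xi_i)\,d\xi .
\]
It is smooth and convex, and it lies between $\max$ and $\max+\delta$. Its
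partial derivatives are nonnegative and add up to $1$. An entry that lies more
than $2\delta$ below another one can be omitted, and ${\max}_\delta(a_0)=a_0$.
By the chain rule, the regularized maximum of mean convex functions is mean
convex.

\begin{proof}[\textbf{\textup{Proof of Proposition~\ref{smoothing}}}]
Choose $c>0$ with $\psi<-5c$ on the singular set. Put
\[
d=\dist(\cdot,D\setminus E),\qquad\phi=d^{-2n},\qquad Y=\{t\le d\le3t\},
\]
where $t>0$ is small. The compact set $\p E\cap\{\psi\ge-5c\}$ consists of
regular points. Hence, for small $t$, the function $d$ is smooth near
$Y\cap\{\psi\ge-4c\}$.

\textbf{Step 1: Mean convex supports.}
Let $x\in Y$ with $\psi(x)\le-c$, and let $b$ be as in Lemma~\ref{parallel}(i).
For small $t$ we have $\Delta b(x)<0$. Write a unit vector at $x$ as
$e=\cos\theta\,\nabla b+\sin\theta\,e'$, with a unit vector $e'\perp\nabla b$.
Since $\nabla^2b(\nabla b,\cdot)=0$,
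\[
\tr_{e^\perp}\nabla^2b=\cos^2\theta\,\Delta b+\sin^2\theta\,\tr_{e'^\perp}\nabla^2b
\le\cos^2\theta\,\Delta b+\frac{2n}b\sin^2\theta .
\]
Therefore
\begin{align*}
\tr_{e^\perp}\nabla^2(b^{-2n})
&=2n\,b^{-2n-1}\Big(-\tr_{e^\perp}\nabla^2b+\frac{2n+1}b\sin^2\theta\Big)\\
&\ge2n\,b^{-2n-1}\Big(-\cos^2\theta\,\Delta b+\frac{\sin^2\theta}b\Big)>0 .
\end{align*}
So $b^{-2n}$ is mean convex at $x$, and it touches $\phi$ from below at $x$. In
particular, if $\phi$ is smooth near $x$, then $\phi$ is mean convex at $x$.

\textbf{Step 2: Gluing the supports.}
Fix $\ve>0$ with $(3t)^{-2n}+2\ve<(2t)^{-2n}$. For $x$ in the compact set
$Y_0=Y\cap\{\psi\le-4c\}$ put
\[
\phi_x=b^{-2n}-\dist(x,\cdot)^4+\ve_x .
\]
This function is mean convex on a small closed ball
$B_x\subset E\cap\{\psi<-3c\}$ around $x$, of radius $r_x$. Take
$0<\ve_x<\min(\ve,r_x^4)$. Then
\[
\phi_x(x)>\phi(x),\qquad\phi_x<\phi\ \text{ on }\p B_x,\qquad
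\phi_x<\phi+\ve\ \text{ on }B_x .
\]
Finitely many of the open sets $\{\phi_x>\phi\}$ cover $Y_0$, say those for
$x_1,\dots,x_k$. At each point of $E$, let $\tilde\phi$ be the regularized
maximum of $\phi$ and of those $\phi_{x_i}$ that are defined there.

For small $\delta<\ve$, the entry $\phi_{x_i}$ can be omitted near $\p B_{x_i}$,
and the entry $\phi$ can be omitted near $Y_0$. Consequently $\tilde\phi$ is
smooth near $Y$ and mean convex on $Y\cap\{\psi\le-c\}$. Moreover
$\phi\le\tilde\phi\le\phi+2\ve$, and $\tilde\phi=\phi$ on $\{\psi\ge-3c\}$.

By Sard's theorem, there is a $\tau\in(t,2t)$ such that $\tau^{-2n}$ is a
regular value of $\tilde\phi$ on $Y$. By the choice of $\ve$, the corresponding
level set avoids $\{d=t\}$ and $\{d=3t\}$. So
\[
\Omega'=\{d\ge3t\}\cup\big(Y\cap\{\tilde\phi\le\tau^{-2n}\}\big)
\]
is a smooth compact domain in $E$. It has $h>0$ on
$\p\Omega'\cap\{\psi\le-c\}$, and it agrees with $\{d\ge\tau\}$ on
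$\{\psi\ge-3c\}$.

\textbf{Step 3: Returning to $\p E$ near $Z$.}
Fix a smooth function $\zeta:D\to[0,1]$, independent of $t$, with $\zeta=0$ on
$\{\psi\ge-c\}$ and $\zeta=1$ near $\{\psi\le-2c\}$. For small $t$, the boundary
$\p\Omega'$ contains the inner normal graph of constant height $\tau$ over
$\p E\cap\{\psi\ge-2c\}$, and $\psi\le-c$ on the rest of $\p\Omega'$. Replace
this graph by the graph of height $\tau\zeta$, and call the enlarged domain
$\Omega_t$. It is smooth, and it agrees with $\overline E$ on $\{\psi>-c/2\}$.

Over $\{\psi\ge-c\}$, the new graph is $\p E$ itself, so $h=-\psi>0$ there away
from $Z$. Over the compact set $\p E\cap\{-2c\le\psi\le-c\}$, it converges
smoothly to $\p E$ as $t\to0$. Since $\p E$ has $h\ge c$ on this set, the graph
has $h>0$ for small $t$. Finally, $\Omega_t\supset\{d\ge3t\}$. So the domains
$\Omega_{t_j}$, for a sequence of small $t_j\to0$, have the required properties.
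\end{proof}

\providecommand{\texorpdfstring}[2]{#1}
\end{document}
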